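\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\alph*)}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\av}[1]{\langle #1\rangle}
\def\bbR{\mathbb{R}}
\def\bbE{\mathbb{E}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\V{\mathcal{V}}
\def\e{\varepsilon}
\def\bp{\mathbf{p}}
\def\Ree{\mathrm{Re}\,}
\def\Imm{\mathrm{Im}\,}

\title{A non--perturbative derivation of stochastic inflation\\ in four spacetime dimensions}
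\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The perturbative correlation functions of a massless scalar field with quartic interaction on four--dimensional de Sitter spacetime grow without bound in time. We analyse the unitary dynamics of this field without expanding in the coupling $\lambda$. The model has toroidal spatial sections, a Wick--ordered potential and a cutoff $\Lambda$ on physical momenta. For all values of $\lambda$ and $\Lambda$ and for homogeneous initial states, we prove that the energy density and the fluctuations of the field remain bounded for all times. For $\lambda\to0$ we prove that $\lambda^{1/4}\phi$ converges in law to the branching diffusion proposed by Starobinsky, uniformly in time. The cutoff may diverge like $\lambda^{-\alpha}$ with any $\alpha<1/2$, and it drops out of the limit. The result covers equal--time correlations at arbitrary distances and the statistics of repeated measurements. In particular, it establishes the Starobinsky--Yokoyama equilibrium and the late--time value $\av{\phi^2}\approx0.132\,\lambda^{-1/2}$ in Hubble units.
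\end{abstract}

\tableofcontents

\section{Introduction}

The ultraviolet problem of perturbative quantum field theory on curved spacetimes has been solved in general \cite{BF,HW}, and G\'er\'e, Hack and Pinamonti \cite{GHP} have given a covariant scheme with which the renormalised series can be computed on cosmological spacetimes. As they point out, infrared finiteness is a separate question. It is most pressing for the basic example of inflationary cosmology, the massless minimally coupled field with potential $\lambda\phi^4/4$ on de Sitter spacetime. Here the terms of the series grow like powers of the number $t$ of $e$--folds, and they all become comparable at $t\sim\lambda^{-1/2}$. No finite order of perturbation theory describes the field after that time, however small $\lambda$ is.

Starobinsky \cite{Sta} proposed that the long--wavelength part of the field behaves like a classical diffusion, driven by the modes which leave the horizon. Starobinsky and Yokoyama \cite{SY} deduced from this that the growth stops at $\phi\sim\lambda^{-1/4}$ and that a non--Gaussian equilibrium is reached. This theory, known as stochastic inflation, is the standard tool for light fields in the early universe. It reproduces the leading secular terms of perturbation theory \cite{TW,GGRZ,BS}, and it has been obtained as the first term of systematic expansions, based on the wave functional \cite{GS}, on the static patch \cite{Mir} or on effective field theories \cite{CG,BHS,CC}. The work closest to ours is that of Gorbenko and Senatore \cite{GS}. These derivations use formal expansions whose remainders are not estimated, and the status of the stochastic equation is still being discussed, see e.g.\ \cite{PST,CK}. On the mathematical side, infrared stability is known order by order for massive fields \cite{Hol1,MM}, and the massless field has been approached through expansions on the Euclidean sphere \cite{Hol2}. We are not aware of a non--perturbative proof, in four dimensions, either of the stochastic description or of the weaker statement that the growth stops.

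We prove both statements for the Hamiltonian dynamics of the field. A non--perturbative formulation needs an ultraviolet cutoff, because $\phi^4$ theory in four dimensions is expected to become free when the cutoff is removed at fixed coupling, cf.\ \cite{ADC}. We cut off the interaction at a fixed physical momentum $\Lambda$. The number of interacting degrees of freedom then grows like $e^{3t}$, and it is exponentially large in $\lambda^{-1/2}$ at the times of interest. Our first result is that there is no secular growth, whatever the values of $\lambda$ and $\Lambda$. The second is that stochastic inflation is exact in the limit $\lambda\to0$, uniformly for $0\le t<\infty$. In this limit $\Lambda$ may be so large that the mass counterterm exceeds the dynamically generated mass by a diverging factor.

The proof uses only quantities per unit volume. The energy of the excitations above the Bunch--Davies vacuum is dissipated by the expansion. It also controls a Fisher information, and this allows us to couple the field in the interacting state to a free field in such a way that the difference has a square--integrable gradient. Adding a virial term to the energy, we obtain a Lyapunov function. The Fokker--Planck equation then follows from an exact It\^o formula for the quantum evolution.

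Several ingredients are adapted from other subjects. Estimating Wick powers of a Gaussian field plus a more regular remainder is the method of \cite{DPD,BG}. The diffusion attached to a wave function goes back to stochastic mechanics \cite{Car}, and the resulting bound is a relative of the transport inequalities of \cite{OV}. The virial term is familiar from hypocoercivity \cite{Vil}, and the corrector in Section \ref{sec:FP} is a perturbed test function in the sense of \cite{PSV}.

Section \ref{sec:model} defines the model and states the results, which are proved in Section \ref{sec:proofs}. Explicit consequences are worked out in Section \ref{sec:explicit}, and the last section lists what remains open. The appendix contains mode sums and the results which we quote from the literature.

\section{The quartic model on de Sitter spacetime}\label{sec:model}

\subsection{Basic definitions}

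We set $\hbar$ and the Hubble rate equal to one and consider the metric $-dt^2+a^2dx^2$, $a=e^t$, for $t\ge0$ and $x\in(\bbR/2\pi\mathbb Z)^3$. The spatial volume is $\V=(2\pi a)^3$, the spatial average is denoted by $\fint$, and $\nabla=a^{-1}\partial_x$ is the physical gradient. The mode $k\in\mathbb Z^3$ has physical momentum $\bp=k/a$, and $p=|\bp|$. Functions of $p$ act on fields as Fourier multipliers, and a dot on such a function means $-p\,\partial_p$. The potential is
\[
U(\phi)=V(\e\phi),\qquad \e:=\lambda^{1/4},\qquad V(z)=\tfrac14z^4+v_3z^3+v_2z^2+v_1z,
\]
with fixed real $v_i$. The massless theory is the case $v_i=0$, and $v_2$ describes a squared mass of order $\sqrt\lambda$ and of either sign.

Let $\Lambda\ge2$. The configuration space at time $t$ consists of the real functions $\phi(x)=\sum_{p\le\Lambda}\phi_ke^{ikx}$, with the Euclidean norm $\fint\phi^2=\sum|\phi_k|^2$. The velocity $\varpi=-i\V^{-1}\delta/\delta\phi$ acts on wave functions on this space, and $[\phi_k,\varpi_l^*]=i\delta_{kl}/\V$. We set
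\begin{equation}\label{eq:defs}
R:=\frac1{1+p^2},\qquad \omega:=p^3R,\qquad \gamma:=R-1+i\omega,\qquad b:=\varpi-\gamma\phi .
\end{equation}
The {\bf Bunch--Davies vacuum} of a pair of modes $\pm k\ne0$ is the wave function proportional to $\exp(i\V\gamma|\phi_k|^2)$. It is annihilated by $b_{\pm k}$, it solves the free Schr\"odinger equation up to a phase, and it gives $\phi_k$ the variance $c_k:=1/(2\V\omega)$. For a polynomial $Q$ we define {\bf Wick ordering} by
\begin{equation}\label{eq:wick}
\wick{Q(\phi)}\,:=\big(e^{-\sigma\partial^2/2}Q\big)(\phi),\qquad \sigma(t):=\sum_{0<p\le\Lambda}c_k-Dt,\qquad D:=\frac1{4\pi^2}.
\end{equation}
The Hamiltonian is
\begin{equation}\label{eq:H}
H(t)=\V\fint\Big(\tfrac12\varpi^2+\tfrac12|\nabla\phi|^2+\wick{U(\phi)}\Big).
\end{equation}
Modes with $p>\Lambda$ are free and stay in the vacuum. Thus the state $\psi(t)$ solves $i\partial_t\psi=H\psi$ except at the discrete {\bf entry times} $\log(|k|/\Lambda)$, at which it is multiplied by the vacuum wave function of the new modes. This is the unitary evolution of the full field with the interaction restricted to $p\le\Lambda$.

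We call $\psi(0)$ {\bf admissible} if it is a normalised, translation--invariant Schwartz function. Then $\psi(t)$ has the same properties for all $t$, see Appendix \ref{app:quoted}. The {\bf standard initial state} is the product of the vacuum for $k\neq0$ and a fixed normalised Schwartz function of $\phi_0$. We write $\av A=\av A_t=\av{\psi(t),A\psi(t)}$, and we omit the point $x$ when a quantity does not depend on it.

We shall observe the field in two ways. The {\bf smeared field} is $\phi_h:=\hat h(\bp)\phi$, where $h$ is a real Schwartz function on $\bbR^3$ with $\hat h(0)=\int h=1$. The operators $\phi_h(x)$ commute, so they have a joint law in the state $\psi(t)$. For observations at several times, let $\phi^{\rm s}$ be the part of $\phi$ with $p\le1$. A {\bf reading} at time $t$ is the isometry
\begin{equation}\label{eq:reading}
\psi\longmapsto \mathrm{const}\cdot\exp\Big(-\frac\V4\fint(O-\phi^{\rm s})^2\Big)\,\psi ,
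\end{equation}
where the outcome $O$ is a new variable, a real trigonometric polynomial with the same modes as $\phi^{\rm s}$, which has no dynamics afterwards. This is a von Neumann measurement of the field in each Hubble volume, with an error of order one.

\subsection{Relation to the perturbative and stochastic formulations}

For $t\to\infty$, $\sigma(t)$ tends to $\Lambda^2/8\pi^2+D\log\Lambda$ plus a numerical constant. Hence \eqref{eq:wick} is the cutoff version of the Hadamard subtraction, and it does not remove the infrared growth: the free field has $\av{\wick{\phi^2}}=Dt+O(1)$. In the notation of \cite[Section 2.2]{GHP}, the state--dependent part $w(x,x)$ of the two--point function grows like $Dt$, and so does the effective squared mass $3\lambda w(x,x)$ in their Feynman rules. This is the origin of the secular terms.

In the variables $X=\e\phi$ and $s=\e^2t$, Starobinsky's equation reads
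\begin{equation}\label{eq:SDE}
dX=-\tfrac13V'(X)\,ds+\tfrac1{2\pi}\,dW,
\end{equation}
where $W$ is a Brownian motion. Its invariant law is
\begin{equation}\label{eq:equil}
\nu_\infty(dz)=\mathrm{const}\cdot\exp\big(-\tfrac{8\pi^2}3V(z)\big)\,dz .
\end{equation}
Two comoving points are expected to feel the same noise until their distance exceeds the Hubble radius, and independent noises afterwards. We formalise this as follows.

\begin{defi}\label{def:scaling}
Fix $\alpha<1/2$ and $n\ge1$. A {\bf scaling sequence} is a sequence of data $(\lambda,\Lambda,t_*,x_1,\dots,x_n)$ such that $\lambda\to0$, $2\le\Lambda\le\lambda^{-\alpha}$ and
\[
\sqrt\lambda\,t_*\to s_*\in[0,\infty],\qquad \sqrt\lambda\,\log^+\!\big(e^{t_*}|x_j-x_l|\big)\to r_{jl}\in[0,\infty].
\]
The associated {\bf branching diffusion} $(X_1(s),\dots,X_n(s))$, $-s_*\le s\le0$, consists of solutions of \eqref{eq:SDE} driven by Brownian motions with $d[W_j,W_l]=1_{\{s<-r_{jl}\}}ds$. If $s_*<\infty$, it starts from $X_j(-s_*)=0$. If $s_*=\infty$, then, before all the finite times $-r_{jl}$, components with $r_{jl}<\infty$ coincide, and the distinct components are independent and stationary with law $\nu_\infty$.
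\end{defi}

The triangle inequality gives $r_{jl}\le\max(r_{jm},r_{ml})$, so the definition is consistent. Every sequence of data with $\lambda\to0$ and $2\le\Lambda\le\lambda^{-\alpha}$ has a scaling subsequence. A statement about all scaling sequences is therefore uniform in the time, the positions and the cutoff.

\subsection{Main results}

\begin{theo}\label{th:bounded}
Let $\lambda>0$ and $\Lambda\ge2$ be arbitrary. For every admissible initial state,
\[
\sup_{t\ge0}\,\av{\varpi^2+|\nabla\phi|^2+\phi^2+\phi^4}_t<\infty .
\]
The upper limit of this expectation value for $t\to\infty$ is bounded by a constant which depends only on $V$, $\lambda$ and $\Lambda$.
\end{theo}

\begin{theo}\label{th:main}
Let $\alpha<1/2$ and consider the standard initial state. There are $C,\lambda_0>0$ such that $|\av{\wick{\phi^2}}_t|\le C\lambda^{-1/2}$ for all $t\ge0$, $\lambda\le\lambda_0$ and $2\le\Lambda\le\lambda^{-\alpha}$. Moreover, the following hold along every scaling sequence.
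\begin{enumerate}
\item The joint law of $\big(\lambda^{1/4}\phi_h(x_j)\big)_j$ in the state $\psi(t_*)$ converges weakly to the law of $(X_j(0))_j$, and the moments of order one and two converge.
\item $\sqrt\lambda\,\av{\wick{\phi^2}}_{t_*}\to\bbE X_1(0)^2$.
\item Let $-s_*<s_1<\dots<s_m\le0$, and let $O_i$ be the outcomes of successive readings at the times $t_*+s_i/\sqrt\lambda$. Then $\big(\lambda^{1/4}O_i(x_j)\big)_{i,j}$ converges in law to $(X_j(s_i))_{i,j}$.
\end{enumerate}
\end{theo}

\begin{rem}
The squared--mass counterterm contained in $\wick U$ is of order $\lambda\Lambda^2$. For $\Lambda\gg\lambda^{-1/4}$ it is much larger than the squared mass of order $\sqrt\lambda$ which governs \eqref{eq:SDE}, so Theorem \ref{th:main} includes a non--trivial renormalisation. Part c) shows that the field becomes classical in an operational sense: in the limit, earlier readings do not change the statistics of later ones.
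\end{rem}

\section{Non--perturbative control of the infrared dynamics}\label{sec:proofs}

The argument has four steps.
\begin{enumerate}[label=\arabic*.]
\item In Section \ref{sec:balance} we derive exact balance equations for the energy and for a virial.
\item In Section \ref{sec:coupling} we couple the interacting field to a free one and estimate the Wick polynomials in these equations.
\item In Section \ref{sec:lyapunov} we construct a Lyapunov function, which proves Theorem \ref{th:bounded}.
\item In Sections \ref{sec:FP} and \ref{sec:limit} we derive the Fokker--Planck equation with an error bound and pass to the limit.
\end{enumerate}

The first three steps are carried out in two regimes at once, with auxiliary parameters $\eta$ and $\theta$.
\begin{itemize}
\item[(F)] $\lambda$ and $\Lambda$ are fixed, and the positive constants $c,C$ may depend on $V,\lambda,\Lambda$. We take $\theta=1/2$ and a small $\eta>0$ depending on $\Lambda$.
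\item[(W)] $\lambda$ is small and $\Lambda\le\lambda^{-\alpha}$, where we may assume $1/4\le\alpha<1/2$. The constants do not depend on $\lambda$ or $\Lambda$. We take $\kappa:=2-4\alpha\in(0,1]$, $\eta:=\e^{\kappa/2}$ and $\theta:=1-\kappa/3$.
\end{itemize}
No constant depends on time, and $C_0,C_*$ denote numerical constants. In both regimes $\beta:=(3+\theta)/4<1$ and
\begin{equation}\label{eq:small}
\eta\le\tfrac14,\qquad C_*\eta\log\Lambda\le1,\qquad \e+\e^2\log\Lambda\le C\eta ,
\end{equation}
where $C_*$ is the constant appearing in \eqref{eq:virialbound} below.

\subsection{Balance equations}\label{sec:balance}

Between entry times, let $\dot A=\partial_tA+i[H,A]$. We have $\dot\phi=\varpi$ and $\dot\varpi_k=-3\varpi_k-p^2\phi_k-(\wick{U'})_k$. By \eqref{eq:riccati} this becomes
\begin{equation}\label{eq:eom}
\dot\phi_k=b_k+\gamma\phi_k,\qquad \dot b_k=-(3+\gamma)b_k-(\wick{U'})_k .
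\end{equation}
Fix a smooth function $g\ge0$ with $g(p)=p^2$ for $p\le1$ and $g(p)=0$ for $p\ge2$. With $I_k:=\av{\phi_k\psi,b_k\psi}$ and sums over $p\le\Lambda$, we define
\begin{align*}
\E_0&:=\tfrac12\sum\|b_k\psi\|^2,& \E&:=\E_0+\av{\wick U},& G&:=\sum g\,\|\phi_k\psi\|^2,\\
J&:=\sum R\,\Ree I_k,& S&:=\sum R\,\|\phi_k\psi\|^2,& S_{\rm ren}&:=S-\sum_{k\neq0}Rc_k+Dt .
\end{align*}
By translation invariance, different modes do not mix in such quadratic expressions. For example, $\|b(x)\psi\|^2=2\E_0$ for every $x$.

\begin{lem}\label{le:balance}
The functions $\E_0,\E,G,J,S_{\rm ren}$ are continuous in $t$. Between entry times, with $m:=\sum_{k\ne0}(1-R)c_k$,
\begin{align}
\dot\E&=-\sum(2+R)\|b_k\psi\|^2-\av{\wick{U'}\,(1-R)\phi}+(m+\tfrac D2)\av{\wick{U''}},\label{eq:energy}\\
\dot J+\tfrac32\dot S_{\rm ren}&=\sum R\|b_k\psi\|^2-2\Ree\sum R\gamma I_k+\tfrac32D-\av{\wick{U'}\,R\phi},\label{eq:virial}\\
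\dot G&=\sum\big(\dot g-2(1-R)g\big)\|\phi_k\psi\|^2+2\sum g\,\Ree I_k .\label{eq:gradient}
\end{align}
\end{lem}

\begin{proof}
New modes are annihilated by $b_k$, have $g=0$, and have variance $c_k$. They add to $\phi(x)$ an independent Gaussian variable whose variance is the jump of $\sigma$, so $\av{\wick U}$ does not jump. This proves continuity.

From \eqref{eq:eom} we get $\dot\E_0=-\sum(2+R)\|b_k\psi\|^2-\Ree\av{\wick{U'}\psi,b\psi}$. Moreover,
\[
\tfrac d{dt}\av{\wick U}=\Ree\av{\wick{U'}\psi,(b+\gamma\phi)\psi}-\tfrac12\dot\sigma\av{\wick{U''}},\qquad \dot\sigma=-2m-D .
\]
The part $i\omega\phi$ of $\gamma\phi$ does not contribute to the real part, and \eqref{eq:energy} follows. Next,
\begin{align*}
\tfrac d{dt}\|\phi_k\psi\|^2&=2\Ree I_k-2(1-R)\|\phi_k\psi\|^2,\\
\dot I_k&=\|b_k\psi\|^2-(3+2i\omega)I_k-\av{\phi_k\psi,(\wick{U'})_k\psi}.
\end{align*}
The first identity gives \eqref{eq:gradient}. Since $\dot R=2R(1-R)$ and $Rc_k$ is constant, it also gives $\dot S_{\rm ren}=2J+D$. The second identity and $\dot R-2i\omega R=-2R\gamma$ then give \eqref{eq:virial}.
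\end{proof}

\subsection{A coupling with the free field}\label{sec:coupling}

In this section the time is fixed, and translations and convolution kernels refer to physical lengths. We call the modes with $1<p\le\Lambda$ {\bf hard} and denote the projection onto them by $\Pi$. For a random field $\Phi$ with translation--invariant law, $\|\Phi\|_q:=(\bbE|\Phi(x)|^q)^{1/q}$. We set
\[
\K:=1+\E_0+G,\qquad \M:=\K+|\av{\wick U}| .
\]

\begin{lem}\label{le:coupling}
There is a pair $(\phi,Y)$ of random fields with translation--invariant joint law such that $\phi$ has the density $|\psi|^2$, $Y$ is the centred Gaussian field of hard modes with $\bbE|Y_k|^2=c_k$, and $Z:=\phi-Y$ satisfies
\[
\|\nabla\Pi Z\|_2^2\le8\E_0+1,\qquad \|\nabla Z\|_2^2\le8\K .
\]
\end{lem}

\begin{proof}
Let $\rho=|\psi|^2$, and let $\mathsf c$ be the multiplier which equals $c_k$ on hard modes and zero on the others. Where $\psi\ne0$, we have $\Imm(b\psi/\psi)=-(2\V)^{-1}\delta\log\rho/\delta\phi-\omega\phi$. Therefore
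\[
\mathsf c\,\frac{\delta\log\rho}{\delta\phi}=-\Pi\phi+\zeta(\phi),\qquad \zeta:=-\omega^{-1}\Pi\,\Imm\frac{b\psi}\psi .
\]
Since $p\le2\omega$ on hard modes, $\int\rho\fint|\nabla\zeta|^2\le4\sum\|b_k\psi\|^2=8\E_0$. The density $\rho$ is a stationary solution of the Fokker--Planck equation of
\[
d\phi_u=(-\Pi\phi_u+\zeta(\phi_u))\,du+\sqrt{2\mathsf c}\,dW_u,
\]
where $u$ is an auxiliary time, and the drift is in $L^2(\rho)$. By the superposition principle (Appendix \ref{app:quoted}), on any interval $[0,T]$ this equation has a weak solution all of whose marginals are $\rho$. Let $Y_u$ be the stationary solution of $dY_u=-Y_u\,du+\sqrt{2\mathsf c}\,dW_u$ with the same $W$ and an independent initial value. Then
\[
\Pi\phi_T-Y_T=e^{-T}(\Pi\phi_0-Y_0)+\int_0^Te^{u-T}\zeta(\phi_u)\,du .
\]
For large $T$, Minkowski's inequality gives $\bbE\fint|\nabla(\Pi\phi_T-Y_T)|^2\le8\E_0+1$. We translate the pair $(\phi_T,Y_T)$ by an independent uniform vector, which does not change either marginal. The modes with $p\le1$ contribute at most $G$ to $\|\nabla Z\|_2^2$.
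\end{proof}

The fields $Y$ and $Z$ are not independent, and $Y$ is large when $\Lambda$ is. The next lemma shows that Wick powers of $Y$ are nevertheless almost orthogonal to slowly varying fields. Wick products of $Y$ refer to its own covariance.

\begin{lem}\label{le:wick}
Let $1\le j\le3$, and let $\mathsf Y$ be the Wick product of $j$ translates of $Y$. Let $\Phi=\Phi_1\Phi_2\Phi_3$, where $(Y,\Phi_1,\Phi_2,\Phi_3)$ has a translation--invariant law and, for some $M\ge1$,
\[
\|\Phi_i\|_4\le CM^{1/4},\qquad \|\nabla\Phi_i\|_2\le C\e M^{1/2}.
\]
Then $\e^j|\bbE[\mathsf Y\Phi]|\le C\eta M^\beta$, uniformly in the translations.
\end{lem}

\begin{proof}
Put $q=1/\beta\in(1,4/3)$, so that $\|\Phi\|_q\le CM^{3/4}$. Interpolation between $L^2$ and $L^4$ gives
\[
\|\Phi_i(\cdot+y)-\Phi_i\|_{4/(1+\theta)}\le C(\e|y|)^\theta M^{(1+\theta)/4},
\]
and H\"older's inequality yields $\|\Phi(\cdot+y)-\Phi\|_q\le C(\e|y|)^\theta M^\beta$. Let $\Delta=\nabla^2$. The kernel of $\Delta e^{u\Delta/2}$ has integral zero, hence $\|\Delta e^{u\Delta/2}\Phi\|_q\le C\e^\theta u^{\theta/2-1}M^\beta$. We insert these bounds into
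\[
\bbE[\mathsf Y\Phi]=\bbE[(e^\Delta\mathsf Y)\Phi]-\int_0^1\bbE\big[(e^{u\Delta/2}\mathsf Y)(\Delta e^{u\Delta/2}\Phi)\big]\,du .
\]
By hypercontractivity, the $L^{q'}$ norm of $e^{u\Delta/2}\mathsf Y$ is at most a constant times its $L^2$ norm, and by Wick's theorem
\[
\|e^{u\Delta/2}\mathsf Y\|_2^2\le j!\sum_{k_1,\dots,k_j\ \mathrm{hard}}c_{k_1}\cdots c_{k_j}\,e^{-u|\bp_1+\dots+\bp_j|^2}.
\]
By \eqref{eq:hardsums} this is at most $C\Lambda^{2j}\min(1,(\Lambda^2u)^{-1})$ for $0<u\le2$. For $u=2$ it is also at most $C\Lambda^j$. For $j\le2$ this follows from the previous bound. For $j=3$ we sum over $k_1$ at fixed $k_1+k_2$, using $\sum_kc_kc_{l-k}\le\sum_kc_k^2\le C\Lambda/\V$, then over $k_1+k_2$, which gives a factor $C\V$, and finally over $k_3$. Since $0<\theta<1$, we obtain
\[
\e^j|\bbE[\mathsf Y\Phi]|\le C\big(\e^j\Lambda^{j/2}+\e^{j+\theta}\Lambda^{j-\theta}\big)M^\beta .
\]
This proves the claim in regime (F). In regime (W) we have $\Lambda\le\e^{\kappa-2}$, so the first term in the bracket is at most $\e^{\kappa/2}$. The second is at most $\e$ to the power $3\theta-j+\kappa(j-\theta)\ge\kappa(2-\theta)\ge\kappa$.
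\end{proof}

From now on we write
\[
z:=\e Z,\qquad N:=\|z\|_4^4,\qquad \Gamma:=\bbE[V'(z)(1-R)z].
\]
By \eqref{eq:softsums}, $\sigma':=\sigma-\|Y\|_2^2$ is bounded uniformly in $t$ and $\Lambda$. For a polynomial $Q$ of degree at most four, the addition formula for Hermite polynomials gives
\begin{equation}\label{eq:expand}
\wick{Q(\e\phi)}=\sum_{j\ge0}\frac{\e^j}{j!}\wick{Y^j}\,\tilde Q^{(j)}(z),\qquad \tilde Q:=e^{-\e^2\sigma'\partial^2/2}Q .
\end{equation}
Here $\tilde Q-Q$ has degree at most $\deg Q-2$ and coefficients $O(\e^2)$.

\begin{propo}\label{pr:static}
We have $c\M\le\K+N\le C\M$ and $\Gamma\ge-C\eta\M^\beta$. Up to errors bounded by $C\eta\M^\beta$,
\begin{enumerate}
\item $\av{\wick U}=\bbE V(z)$,
\item $\av{\wick{U'}(1-R)\phi}-(m+\tfrac D2)\av{\wick{U''}}=\Gamma$,
\item $\av{\wick{U'}R\phi}=\bbE[zV'(z)]-\Gamma$.
\end{enumerate}
\end{propo}

\begin{proof}
We apply Lemma \ref{le:wick} with $M=\K+N$ and $\Phi_i\in\{1,z\}$ to the terms $1\le j\le3$ of \eqref{eq:expand}. The term $j=4$ has mean zero. This gives a) with the error $C\eta M^\beta$. Since $N/8-C\le\bbE V(z)\le N+C$ and $\beta<1$, Young's inequality shows that $M$ and $\M$ are comparable. In the same way we get $|\av{\wick{U''}}|\le C\e^2\M^\beta$.

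The multiplier $R$ is the convolution with the probability density $\check R(y)=e^{-|y|}/4\pi|y|$. Because $V''$ is bounded below,
\begin{align*}
\Gamma&=\tfrac12\int\check R(y)\,\bbE\big[(V'(z(y))-V'(z(0)))(z(y)-z(0))\big]\,dy\\
&\ge-C\|z\|_2\|\nabla z\|_2\ge-C\e\M^{3/4}.
\end{align*}

Let $T$ be $1$ or $R$, and $m_T:=\sum_{\rm hard}Tc_k$. We write $\wick{U'}\,T\phi=\wick{V'(\e\phi)}\,(\e TY+Tz)$, expand by \eqref{eq:expand}, and use
\[
\wick{Y^j}\,TY=\wick{Y^j\,TY}+j\,m_T\wick{Y^{j-1}} .
\]
The terms containing $m_T$ add up to $m_T\wick{U''}$. The term without $Y$ is $\tilde V'(z)Tz$. The term of fourth order in $Y$ has mean zero. Every other term is an average of terms covered by Lemma \ref{le:wick}, with $\Phi_i\in\{1,z,Rz\}$. Hence
\[
\av{\wick{U'}\,T\phi}=\bbE[V'(z)Tz]+m_T\av{\wick{U''}}+O(\eta\M^\beta).
\]
By \eqref{eq:softsums} and \eqref{eq:hardsums}, $m-(m_1-m_R)=O(1)$ and $m_R\le C\log\Lambda$. In view of \eqref{eq:small}, b) and c) follow.
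\end{proof}

\subsection{A Lyapunov function}\label{sec:lyapunov}

We define
\[
\F:=\E+\eta\big(J+\tfrac32S_{\rm ren}+G\big).
\]

\begin{propo}\label{pr:lyapunov}
In both regimes and for every admissible initial state,
\begin{gather}
\dot\F\le-2\E_0-c\eta\M+C\eta,\label{eq:Fdot}\\
\tfrac12\E_0+c\eta\M+(\tfrac32-2\eta)\eta S-C\le\F\le C\M+(\tfrac32+2\eta)\eta S,\label{eq:Fbounds}\\
\F(t)\le e^{-c\e^2t}\F(0)+C\eta\e^{-2}.\label{eq:Fdecay}
\end{gather}
\end{propo}

\begin{proof}
By \eqref{eq:energy} and Proposition \ref{pr:static},
\begin{equation}\label{eq:energybound}
\dot\E\le-4\E_0-\Gamma+C\eta\M^\beta .
\end{equation}
Lemma \ref{le:coupling} gives $\sum_{1<p\le2}\|\phi_k\psi\|^2\le C_0(1+\E_0)$. Since $\dot g=-2g$ for $p\le1$, \eqref{eq:gradient} and the Cauchy--Schwarz inequality imply
\begin{equation}\label{eq:Gdot}
\dot G\le-G+C_0(1+\E_0).
\end{equation}
Next, $|R\gamma|\le\min(p,1/p)$. Lemma \ref{le:coupling} and \eqref{eq:hardsums} thus give $\sum|R\gamma|^2\|\phi_k\psi\|^2\le C_0(\K+\log\Lambda)$, so that
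\[
2\Big|\sum R\gamma I_k\Big|\le\tfrac12G+1+C_0\E_0\log\Lambda .
\]
We combine this with \eqref{eq:virial}, \eqref{eq:Gdot}, Proposition \ref{pr:static} c) and $\bbE[zV'(z)]\ge N/2-C$, and find
\begin{equation}\label{eq:virialbound}
\tfrac d{dt}\big(J+\tfrac32S_{\rm ren}+G\big)\le C_*\E_0\log\Lambda-\tfrac12(G+N)+\Gamma+C\M^\beta .
\end{equation}
Adding $\eta$ times this inequality to \eqref{eq:energybound} gives
\[
\dot\F\le-3\E_0-\tfrac\eta2(G+N)-(1-\eta)\Gamma+C\eta\M^\beta .
\]
The lower bound on $\Gamma$, the comparison of $\M$ with $\K+N$ and Young's inequality now prove \eqref{eq:Fdot}.

The bounds \eqref{eq:Fbounds} follow, again by Young's inequality, from
\[
\eta|J|\le\tfrac14\E_0+2\eta^2S,\qquad |S_{\rm ren}-S|\le C_0\log\Lambda,\qquad \av{\wick U}\ge\tfrac18N-C-C\eta\M^\beta .
\]
Finally, $S\le2\|Z\|_2^2+2m_R\le C\e^{-2}\M$, so that $\F\le C\eta\e^{-2}\M$. Hence $\dot\F\le-c\e^2\F+C\eta$ between entry times. As $\F$ is continuous, \eqref{eq:Fdecay} follows.
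\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bounded}]
In regime (F), \eqref{eq:Fbounds} and \eqref{eq:Fdecay} show that $\M$ is bounded and that $\limsup\M\le C$ for every initial state. The expectation value in the theorem is at most $C\M$, because $\phi=Y+Z$, $\varpi=b+\gamma\phi$ and $|\gamma|\le p$.
\end{proof}

In the rest of this section we work in regime (W).

\begin{coro}\label{co:apriori}
For the standard initial state and all $t\ge0$,
\begin{equation}\label{eq:apriori}
\e^2S\le C,\qquad \e^2\K\le C\eta,\qquad \e^2\int_t^{t+\e^{-2}}\big(\M+\eta^{-1}\E_0\big)\,dt'\le C,
\end{equation}
and moreover $\e^2S(t)\le C\e^2(\eta^{-1}+t)$. For any admissible initial state, \eqref{eq:apriori} holds with the same constants after a time which depends on the state and on $\lambda,\Lambda$.
\end{coro}

\begin{proof}
In the standard state $G(0)\le C$, and only the zero mode contributes to $\E$, $J$ and $S_{\rm ren}$ at $t=0$. Thus $\F(0)\le C$, and $\F\le C\eta\e^{-2}$ at all times. For other states the latter bound holds eventually. Now \eqref{eq:Fbounds} bounds $S$ and $\E_0$, and then \eqref{eq:Gdot} bounds $G$. The integral bound follows by integrating \eqref{eq:Fdot}. The additional bound on $S$ follows from $\dot\F\le C\eta$.
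\end{proof}

\subsection{The Fokker--Planck equation}\label{sec:FP}

Let $0\le\chi_0\le1$ be a smooth function of $p$ which equals one for $p\le1/2$ and zero for $p\ge1$. We define the {\bf coarse--grained field}
\[
B:=\chi\phi,\qquad \chi:=R^{1/2}\chi_0 .
\]
The factor $R^{1/2}$ compensates the residual time dependence of free modes outside the horizon. In the coupling of Lemma \ref{le:coupling}, $B=\chi Z$, so $\|\e B\|_4^4\le C\M$. We also have $\|B\|_2^2\le S$ and $\|\nabla B\|_2^2\le G$.

For comoving points $x_1,\dots,x_n$ and $f\in C_c^\infty(\bbR^n)$, we use the letter $f$ also for the operator $f(\e B(x_1),\dots,\e B(x_n))$, and similarly for the partial derivatives $f_j$, $f_{jl}$. Let
\begin{equation}\label{eq:L}
L_tf:=\frac12\sum_{j,l}D_{jl}(t)f_{jl}-\frac13\sum_jV'(z_j)f_j,\qquad D_{jl}(t):=\frac1\V\sum_k\frac{\chi_0\dot\chi_0}{p^3}\,e^{ik(x_j-x_l)},
\end{equation}
where $z_1,\dots,z_n$ are the arguments of $f$. By Poisson summation,
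\begin{equation}\label{eq:poisson}
D_{jl}(t)=\sum_{k\in\mathbb Z^3}\mathsf D\big(a(x_j-x_l+2\pi k)\big),\qquad \mathsf D(0)=-\frac1{2\pi^2}\int_0^\infty\chi_0\chi_0'\,dp=D,
\end{equation}
with a Schwartz function $\mathsf D$. In particular $D_{jl}$ is bounded.

\begin{propo}\label{pr:FP}
If \eqref{eq:apriori} holds for $t\ge t_1$, then for all $t_2\ge t_1$ and uniformly in the points $x_j$,
\[
\Big|\av f_{t_2}-\av f_{t_1}-\e^2\int_{t_1}^{t_2}\av{L_tf}_t\,dt\Big|\le C_f\sqrt\eta\,\big(1+\e^2(t_2-t_1)\big).
\]
\end{propo}

\begin{proof}
We first derive an exact It\^o formula. Put $\varsigma:=R^{1/2}\dot\chi_0$, which is supported in $1/2\le p\le1$. Then $\dot\chi=(1-R)\chi+\varsigma$, and \eqref{eq:eom} gives
\begin{equation}\label{eq:Bdot}
\dot B=\chi b+(\varsigma+i\omega\chi)\phi,\qquad \dot f=\frac\e2\sum_j\big(f_j\dot B(x_j)+\dot B(x_j)f_j\big).
\end{equation}
Thus $\frac d{dt}\av f=\e\sum_j\Ree\av{f_j\psi,\dot B(x_j)\psi}$, and the term $i\omega\chi\phi$ drops out. Since $b^*-b=2i\omega\phi$, we have $(\varsigma\phi)(x_j)=(A^*-A)/2i$ with $A:=(\varsigma\omega^{-1}b)(x_j)$. Commuting $A^*$ to the left and using $\chi\varsigma/\omega=\chi_0\dot\chi_0/p^3$, we find
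\[
\av{f_j\,(\varsigma\phi)(x_j)}=-\Imm\av{f_j\psi,A\psi}+\frac1{2i}\av{[f_j,A^*]},\qquad \frac1{2i}[f_j,A^*]=\frac\e2\sum_lD_{jl}f_{jl}.
\]
Consequently,
\begin{equation}\label{eq:ito}
\frac d{dt}\av f=\frac{\e^2}2\sum_{j,l}D_{jl}\av{f_{jl}}+\e\sum_j\Ree\av{f_j\psi,((\chi+i\varsigma/\omega)b)(x_j)\psi}.
\end{equation}

To convert the last term into a force, we add the corrector
\[
\mathcal C:=\frac\e3\sum_j\Ree\av{f_j\psi,(\chi b)(x_j)\psi},\qquad |\mathcal C|\le C\e\E_0^{1/2}\le C\sqrt\eta .
\]
Neither $\av f$ nor $\mathcal C$ jumps at entry times. By \eqref{eq:eom} and \eqref{eq:ito},
\begin{align}
\frac d{dt}\big(\av f+\mathcal C\big)={}&\frac{\e^2}2\sum_{j,l}D_{jl}\av{f_{jl}}-\frac{\e^2}3\sum_j\av{f_j\,(\chi\wick{V'(\e\phi)})(x_j)}\notag\\
&+\e\sum_j\Ree\av{f_j\psi,(\varrho b)(x_j)\psi}+\frac\e3\sum_j\Ree\av{\dot f_j\psi,(\chi b)(x_j)\psi},\label{eq:corrected}
\end{align}
where $\varrho:=i\varsigma/\omega+(\dot\chi-\gamma\chi)/3$.

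We claim that the second line is $O(\e^2\sqrt{\K\E_0})$. Since $|\varrho|\le Cp$, we can write $\varrho b=\nabla\cdot\mathbf b$, where $\mathbf b$ is a bounded vector multiplier applied to $b$, so that $\|\mathbf b(x)\psi\|\le C\E_0^{1/2}$. The quantity $\av{f_j\psi,\mathbf b(x_j)\psi}$ is unchanged when all the points are translated together. Differentiating with respect to the translation, we obtain
\[
\av{f_j\psi,(\varrho b)(x_j)\psi}=-\e\sum_l\av{f_{jl}\nabla B(x_l)\psi,\mathbf b(x_j)\psi}=O\big(\e\sqrt{\K\E_0}\big).
\]
For the other term we apply \eqref{eq:Bdot} to $f_j$ and commute $\dot B$ to the right. The commutators $[\dot B(x),B(y)]$ are numbers bounded by $\V^{-1}\sum\chi^2\le C$. Moreover $\|\dot B(x)\psi\|\le C\K^{1/2}$, because $|\varsigma+i\omega\chi|\le Cp$ and this multiplier vanishes for $p>1$. Hence $\|\dot f_j\psi\|\le C\e\K^{1/2}$, which proves the claim.

The force term in \eqref{eq:corrected} depends only on the configuration, so we may compute it in the coupling. Translating all points together turns $f_j$ into a bounded random field with $\|\nabla f_j\|_2\le C\e\K^{1/2}$. We expand $\wick{V'(\e\phi)}$ by \eqref{eq:expand} and apply Lemma \ref{le:wick} with $\Phi_1=f_j$. Denoting by $\check\chi$ the Schwartz kernel of $\chi$, which has integral one, we get
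\[
\av{f_j\,(\chi\wick{V'(\e\phi)})(x_j)}=\int\check\chi(y)\,\bbE\big[f_j\,V'(z(x_j+y/a))\big]\,dy+O(\eta\M).
\]
Now $\|z(x_j+y/a)-\e B(x_j)\|_2\le C\e(1+|y|)\K^{1/2}$, and both variables have $L^4$ norm at most $C\M^{1/4}$. By the Cauchy--Schwarz inequality, the integral equals $\av{f_jV'(\e B(x_j))}+O(\e\M)$. Altogether,
\[
\frac d{dt}\big(\av f+\mathcal C\big)=\e^2\av{L_tf}+\e^2\,O\big(\eta\M+\sqrt{\M\E_0}\big).
\]
Since $\sqrt{\M\E_0}\le\sqrt\eta\,(\M+\eta^{-1}\E_0)$, the proposition follows from \eqref{eq:apriori}.
\end{proof}

\subsection{Identification of the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{th:main}]
We begin by comparing the observables in the theorem with $B$. Lemma \ref{le:coupling} and \eqref{eq:hardsums} give
\begin{equation}\label{eq:compare}
\|\phi_h-B\|_2+\|\phi^{\rm s}-B\|_2+\|Z-B\|_2+\|R^{1/2}\phi-B\|_2\le C(\K+\log\Lambda)^{1/2},
\end{equation}
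because the multipliers which act on $Z$ in these differences are $O(p)$. Moreover,
\[
\av{\wick{\phi^2}}=\|Z\|_2^2+2\bbE[YZ]-\sigma',\qquad |\bbE[YZ]|\le\Big(\sum_{\rm hard}\frac{c_k}{p^2}\Big)^{1/2}\|\nabla Z\|_2\le C(\K\log\Lambda)^{1/2}.
\]
By \eqref{eq:apriori}, $\e$ times the right hand side of \eqref{eq:compare} tends to zero uniformly in $t$, and so does $\e^2(\av{\wick{\phi^2}}-\|B\|_2^2)$. This proves the bound on $\av{\wick{\phi^2}}$. It also reduces a) and b) to the convergence of the law of $(\e B(x_j))_j$ and of its second moments. If $s_*=0$, then $\e^2S(t_*)\to0$ by Corollary \ref{co:apriori} and we are done. Let $s_*>0$. It suffices to show that every subsequence has a further subsequence with the stated limit.

\smallskip\noindent\emph{Convergence in law.} For $-s_*<s\le0$, let $\nu^\lambda_s$ be the law of $(\e B(x_j))_j$ at time $t_*+s/\e^2$. These laws have uniformly bounded second moments. By Proposition \ref{pr:FP}, the functions $s\mapsto\nu_s^\lambda(f)$ are uniformly Lipschitz up to errors which tend to zero. Along a subsequence, $\nu^\lambda_s$ therefore converges weakly, locally uniformly in $s$, to a weakly continuous curve $\nu_s$ of probability measures with bounded second moments. By \eqref{eq:apriori} and Fatou's lemma, the fourth moments of $\nu_s$ are locally integrable in $s$.

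At the time labelled by $s<0$, the physical distance of $x_j$ and $x_l$ tends to zero if $s<-r_{jl}$ and to infinity if $s>-r_{jl}$. The size of the torus tends to infinity. Hence \eqref{eq:poisson} gives $D_{jl}\to D\,1_{\{s<-r_{jl}\}}$ boundedly for almost every $s$. By Proposition \ref{pr:FP}, $\nu_s$ solves the Fokker--Planck equation of the branching diffusion. The cubic drift is integrable, so the superposition principle applies. The stochastic equation has a locally Lipschitz drift and $V''$ is bounded below, so its solutions are global and unique. Therefore $\nu_s$ is obtained from $\nu_{s'}$, for $s'<s$, by running the branching diffusion.

If $s_*<\infty$, Corollary \ref{co:apriori} shows that the second moments of $\nu_s$ are at most $C(s+s_*)$. The curve thus starts from $\delta_0$, and it is identified. Let $s_*=\infty$, and choose $T$ larger than all finite $r_{jl}$. If $r_{jl}<\infty$ and $s\le-T$, then
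\[
\|\e B(x_j)-\e B(x_l)\|_2\le\e\,a|x_j-x_l|\,G^{1/2}\to0 ,
\]
so $z_j=z_l$ almost surely under $\nu_s$. The distinct components evolve independently on $(-\infty,-T]$. The family $(\nu_{s'})$ is tight, and the transition probabilities of \eqref{eq:SDE} converge to $\nu_\infty$ locally uniformly in the starting point. Letting $s'\to-\infty$, we see that under $\nu_{-T}$ the distinct components are independent with law $\nu_\infty$. This identifies the curve in this case as well.

\smallskip\noindent\emph{Second moments.} Let $0<w<\min(1,s_*)$. By \eqref{eq:apriori} there is $t'\in[t_*-w/\e^2,t_*]$ with $\M(t')\le C/w$. Along a subsequence, $\e^2(t'-t_*)\to s'\in[-w,0]$. The fourth moment of $\e B$ at time $t'$ is bounded, so its second moment converges. By \eqref{eq:compare}, $\e^2S(t')\to\bbE X_1(s')^2$. On the other hand, $\dot\F\le C\eta$ and \eqref{eq:Fbounds} give
\[
(\tfrac32-2\eta)\,\e^2S(t_*)\le(\tfrac32+2\eta)\,\e^2S(t')+\frac{C\e^2}{\eta w}+Cw .
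\]
We let $\lambda\to0$ and then $w\to0$, and obtain $\limsup\e^2\|B\|_2^2\le\bbE X_1(0)^2$ at time $t_*$. Together with the convergence in law, this shows that the variables $\e^2B(x_j)^2$ are uniformly integrable. Parts a) and b) follow.

\smallskip\noindent\emph{Readings.} After a reading, $\psi$ is a Schwartz function of $\phi$ and of the outcomes, invariant under their joint translations. Lemmas \ref{le:balance} and \ref{le:coupling} hold with the same proofs, the outcomes being variables without drift or noise. The map \eqref{eq:reading} leaves the law of $\phi$ unchanged, and $\xi:=O-\phi^{\rm s}$ is an independent centred Gaussian field with $\bbE|\xi_k|^2=1/\V$. For $p\le1$, commuting $b_k$ through the Gaussian factor adds $-\frac i2\xi_k$ to it. Hence $J$ is unchanged, and $\E_0$ increases by $\frac18\sum_{p\le1}\V^{-1}\le C$. So $\F$ jumps by at most $C$, and \eqref{eq:apriori} remains valid in the presence of $m$ readings.

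Let $t_i$ be the time of the $i$th reading. Between $t_i$ and $t_{i+1}$ we repeat the proof of Proposition \ref{pr:FP} for test functions which also depend on $\e O_{i'}(x_j)$, $i'\le i$. The only change occurs where all points are translated together, since $\nabla f_j$ now contains $\e\nabla O_{i'}$. It is accounted for by adding $\sum_{i'}\|\nabla O_{i'}\|_2^2$ to $\K$ and $\M$. As $O_{i'}$ is constant in comoving coordinates,
\[
\|\nabla O_{i'}\|_2^2\le Ce^{-2(t-t_{i'})}\K(t_{i'}),
\]
and the integral bound in \eqref{eq:apriori} is preserved. Thus every limit of the joint law of $\e B(x_j)$ and the earlier outcomes solves the Fokker--Planck equation in which the outcomes are frozen coordinates. At time $t_i$ we have $\e\|O_i-B\|_2\to0$ by \eqref{eq:compare}. The law just before the first reading was identified above. Induction on $i$, with the same uniqueness argument and the Markov property of the branching diffusion, proves c).
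\end{proof}

\section{Explicit results for the late--time behaviour}\label{sec:explicit}

Let $X(s)$, $s\ge0$, be the solution of \eqref{eq:SDE} with $X(0)=0$, and let $P_s$ be its transition semigroup.

\begin{coro}\label{co:uniform}
Let $f$ be bounded and continuous, and let $r\ge0$. The following quantities tend to zero for $\lambda\to0$, uniformly in $2\le\Lambda\le\lambda^{-\alpha}$.
\begin{enumerate}
\item For the standard initial state,
\[
\sup_{t\ge0}\Big|\av{f(\lambda^{1/4}\phi_h)}_t-\bbE f(X(\sqrt\lambda t))\Big|,\qquad \sup_{t\ge0}\Big|\sqrt\lambda\av{\wick{\phi^2}}_t-\bbE X(\sqrt\lambda t)^2\Big| .
\]
\item Uniformly over all admissible initial states, the upper limits for $t\to\infty$ of
\[
\Big|\av{f(\lambda^{1/4}\phi_h)}_t-\int f\,d\nu_\infty\Big|,\qquad \Big|\sqrt\lambda\av{\wick{\phi^2}}_t-\int z^2d\nu_\infty\Big|,
\]
and, for points $x,y$ at physical distance $e^{r/\sqrt\lambda}$, of
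\[
\Big|\sqrt\lambda\av{\phi_h(x)\phi_h(y)}_t-\int(P_rz)^2d\nu_\infty\Big| .
\]
\end{enumerate}
\end{coro}

\begin{proof}
If a) failed, it would fail along a scaling sequence. This contradicts Theorem \ref{th:main}, because $X(s)$ converges to $\nu_\infty$ in law and with its second moment. If b) failed along a sequence of couplings, cutoffs and initial states, we could choose the offending times $t_*$ so late that \eqref{eq:apriori} holds from $t_*/2$ onwards and $\sqrt\lambda t_*\to\infty$. The proof of Theorem \ref{th:main} for $s_*=\infty$ uses the initial state only through \eqref{eq:apriori}, so it applies and gives a contradiction. For the last quantity, note that $X_1(0)$ and $X_2(0)$ are independent given their common value at $s=-r$.
\end{proof}

We evaluate these limits for the massless theory, $V(z)=z^4/4$. The moment equations of \eqref{eq:SDE} give $\bbE X(s)^2=Ds-\frac23D^2s^3+\frac45D^3s^5+O(s^7)$, that is,
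\[
\lambda^{-1/2}\,\bbE X(\sqrt\lambda t)^2=\frac t{4\pi^2}-\frac{\lambda t^3}{24\pi^4}+\frac{\lambda^2t^5}{80\pi^6}+\dots
\]
These are the leading secular terms of perturbation theory \cite{TW}. Corollary \ref{co:uniform} a) shows that the function on the left describes the exact $\av{\wick{\phi^2}}_t$ at all times, up to an error $o(\lambda^{-1/2})$. At late times it saturates at
\[
\lambda^{-1/2}\int z^2d\nu_\infty=\sqrt{\frac3{2\pi^2}}\;\frac{\Gamma(3/4)}{\Gamma(1/4)}\;\lambda^{-1/2}\approx0.132\,\lambda^{-1/2},
\]
where $\Gamma$ is now Euler's function. This is the value predicted in \cite{SY}.

Let $0=\mu_0<\mu_1<\dots$ be the eigenvalues of minus the generator of \eqref{eq:SDE}, and let $A_n$ be the squared coefficients of the function $z$ in its orthonormal eigenbasis in $L^2(\nu_\infty)$. At physical distance $\ell=e^{r/\sqrt\lambda}$, the limit in b) is
\[
\int(P_rz)^2d\nu_\infty=\sum_nA_n\,\ell^{-2\mu_n\sqrt\lambda}.
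\]
For the massless theory $A_0=0$, and numerically $\mu_1\approx0.089$ \cite{SY}. On these scales the correlations thus decay with an exponent of order $\sqrt\lambda$, as they would for a free field with a squared mass of that order. For a symmetric double well, $\nu_\infty$ is even, so in the limit the reflection symmetry is restored for every admissible initial state.

\section{Summary and outlook}

For the quartic scalar field on four--dimensional de Sitter spacetime with a physical cutoff, we have shown without recourse to perturbation theory that
\begin{enumerate}
\item secular growth is absent at every value of the coupling,
\item at weak coupling the field is described by Starobinsky's branching diffusion, uniformly in time and independently of the cutoff,
\item at weak coupling and late times its law is close to the Starobinsky--Yokoyama equilibrium for all admissible initial states,
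\item repeated measurements see a classical Markov process in the limit.
\end{enumerate}

The results have the following limitations. The cutoff is not covariant, and we reach only $\Lambda\le\lambda^{-\alpha}$ with $\alpha<1/2$. At $\Lambda\sim\lambda^{-1/2}$ the second--order vacuum energy $\lambda^2\Lambda^4$ reaches the Hubble scale, and we expect that going further requires dressing the operators $b_k$. Translation invariance of the state is used throughout, and the metric is fixed. We control moments up to order two, and we treat unequal times through measurements rather than through Wightman functions. Finally, we have not proved that the state converges for $t\to\infty$ at fixed $\lambda$, nor that the corrections in $\sqrt\lambda$ computed in \cite{GS,BHS} are asymptotic to the exact theory. A version of Proposition \ref{pr:lyapunov} for powers of a localised energy would be a natural first step towards these questions.

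\appendix
\section{Conventions and technical details}

\subsection{Mode functions and mode sums}

The function $u=(1+ip)e^{-ip}$ solves $\ddot u+3\dot u+p^2u=0$, and $\gamma=\dot u/u$. Together with \eqref{eq:defs}, this gives
\begin{equation}\label{eq:riccati}
\dot\gamma+\gamma^2+3\gamma+p^2=0,\qquad \dot R=2R(1-R),\qquad \dot c_k=-2(1-R)c_k .
\end{equation}
We have $Rc_k=1/(16\pi^3|k|^3)$ and $(1-R)c_k=1/(2\V p)$. The momentum lattice has spacing $1/a\le1$, so sums can be compared with integrals uniformly in $t\ge0$. For $L\ge1$,
\begin{equation}\label{eq:softsums}
\sum_{0<p\le L}Rc_k=D(t+\log L)+O(1),\qquad \sum_{0<p\le1}(1-R)c_k=O(1).
\end{equation}
On hard modes $c_k\le1/(\V p)$. For sums over hard modes, $0<u\le2$ and any $\bp'$, it follows that
\begin{equation}\label{eq:hardsums}
\sum c_k\le C_0\Lambda^2,\quad \sum\frac{c_k}{p^2}\le C_0\log\Lambda,\quad \sum c_k^2\le\frac{C_0\Lambda}\V,\quad \sum c_ke^{-u|\bp+\bp'|^2}\le\frac{C_0}u .
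\end{equation}
The last bound is obtained by treating $p\le u^{-1/2}$ and $p>u^{-1/2}$ separately.

\subsection{Results quoted from the literature}\label{app:quoted}

\emph{The propagator.} Between entry times, $H(t)$ is a Schr\"odinger operator in finitely many variables. Its potential is a quartic polynomial, smooth in $t$, whose leading part $\frac14\lambda\V\fint\phi^4$ is positive away from the origin. Such operators are globally elliptic. The domains of their powers are weighted Sobolev spaces which do not depend on $t$ and whose intersection is the Schwartz space \cite{NR}. Kato's theorem \cite{Kato}, applied with the isomorphisms $(H(t)+\mathrm{const})^m$, gives a unitary propagator which preserves each of these spaces and is strongly continuous on them. Hence $\psi(t)$ is a differentiable curve of Schwartz functions between entry times, which justifies all differentiations and commutators above. Translation invariance is preserved because $H(t)$ commutes with translations.

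\smallskip\noindent\emph{The superposition principle} \cite[Theorem 2.5]{Tre}. Let $L_s$ be a diffusion operator on $\bbR^n$ with Borel coefficients, possibly degenerate. Let $(\nu_s)_{0\le s\le T}$ be a weakly continuous curve of probability measures which solves $\partial_s\nu_s=L_s^*\nu_s$ in the sense of distributions, and assume that the coefficients are integrable with respect to $d\nu_s\,ds$. Then the martingale problem for $L_s$ has a solution with marginals $\nu_s$. Equivalently, the corresponding stochastic equation has a weak solution with these marginals.

\smallskip\noindent\emph{Hypercontractivity} \cite[Chapter 5]{Jan}. If $Q$ is a polynomial of degree at most $j$ in jointly Gaussian variables and $q\ge2$, then $\|Q\|_q\le(q-1)^{j/2}\|Q\|_2$.

\end{document}
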